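\documentclass[10pt]{amsart}
\usepackage{amssymb,times,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{col*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\alp}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\kp}{\kappa}
\newcommand{\lmb}{\lambda}
\newcommand{\om}{\omega}
\renewcommand{\phi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sbs}{\subseteq}
\newcommand{\emp}{\emptyset}
\newcommand{\B}{\mathfrak B}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathcal F}
\newcommand{\val}[1]{\|#1\|}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{\noindent{\sc Proof:} }
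\newcommand{\QED}{\mbox{}\hfill QED\par\medskip}

\begin{document}

\title[Stationary reflection and second-order logic]
{Stationary Reflection, Second-Order Logic, and the Monadic Theory of
Well-Orders in $L$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact strength of monadic logic over well-orders in the
constructible universe. Traces of levels of $L$, which Brickhill and Welch
used to build generalised $\Box$-sequences, are used here to define ideals in
the algebra $\B_\kp$ of subsets of $\kp$ modulo the non-stationary ideal,
equipped with the operation of stationary reflection. This leads to:

\smallskip
\noindent{\bf Theorem} $(V=L)$ There is a recursive map $\phi\mapsto\phi^*$ of
first-order sentences such that, for every regular uncountable $\kp$, we have
$\B_\kp\vDash\phi^*$ if and only if $L_{\kp^+}\vDash\phi$ and $\kp$ is either
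Mahlo or the successor of a regular uncountable cardinal.
\smallskip

Thus in $L$ the monadic theory of $\om_2$ is recursively isomorphic to its full
second-order theory. The monadic theory of well-orders is recursively
isomorphic to second-order logic, and has the same L\"owenheim number. No large
cardinals are assumed. We also show that no set forcing over $L$ makes the
monadic theory of well-orders decidable.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the work of Brickhill and Welch \cite{BW} on iterated
stationary reflection. For $\kp$ regular and uncountable and $A\sbs\kp$ put
$$d(A)=\{\alp<\kp:\cf(\alp)>\om\text{ and }A\cap\alp
\text{ is stationary in }\alp\}.$$
Jensen \cite{Je72} proved that in $L$ such a $\kp$ is weakly compact just when
$d(A)\neq\emp$ for all stationary $A$. By iterating the operation one obtains
characterisations of the indescribable cardinals of $L$ (\cite{BaMS},
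\cite{Ba}, \cite{BW}). The key tool of \cite{BW} is the \emph{trace} of a level
of $L$, the set of $\alp$ whose Skolem hull meets $\kp$ in exactly $\alp$. By
condensation, a search for a $<_L$-least witness at $\kp$ is reproduced at the
points of the trace, and so a second-order fact about $\kp$ can be recorded in
the reflection of a stationary set.

We apply this idea to a problem not considered in \cite{BW}: {\em how strong is
monadic logic over the well-orders?} Monadic logic allows quantification over
subsets of a structure, whereas full second-order logic allows quantification
over relations. B\"uchi \cite{BS} showed that the monadic theory of the
ordinals below $\om_2$ is decidable. Shelah \cite{Sh75} reduced the monadic
theory of $\om_2$ to the first-order theory of $\B_{\om_2}$, where
$$\B_\kp=\la\mathcal P(\kp)/NS_\kp,\ \leq,\ d\,\ra .$$
He conjectured there that in $L$ the monadic theory of $\om_2$ is decidable, as
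is that of all well-orders if there is no weakly compact cardinal. He also
noted that Jensen's theorem bears on the Hanf number of monadic logic.

The closest earlier results use forcing. Starting from a weakly compact
cardinal, Gurevich, Magidor and Shelah \cite{GMS} built models in which the
monadic theory of $\om_2$ has any prescribed Turing degree, and a model in which
it interprets the full second-order theory of $\om_2$. Without large cardinals,
Lifsches and Shelah \cite{LS} forced a given real to be recursive in it. For
the class of all \emph{linear} orders the picture is complete: its monadic
theory is as complicated as second-order logic (\cite{GS}, \cite{Sh90}). The
complexity and the L\"owenheim number in the case of well-orders are raised by
Shelah in \cite[Problem 2.7]{Sh00} and the discussion around it.

We show that in $L$ both are as large as they could be. Call a cardinal
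\emph{suitable} if it is Mahlo or is the successor of a regular uncountable
cardinal. So $\om_n$ is suitable for $2\leq n<\om$.

\begin{thm*}[\ref{main}] $(V=L)$
There is a recursive map $\phi\mapsto\phi^*$, from sentences of set theory to
first-order sentences in the language of $\B_\kp$, such that for every regular
uncountable $\kp$
$$\B_\kp\vDash\phi^*\quad\text{iff}\quad\kp\text{ is suitable and }
L_{\kp^+}\vDash\phi.$$
\end{thm*}

\begin{col*}[\ref{single}] $(V=L)$
If $\kp$ is suitable then the monadic theory of $\la\kp,<\ra$ is recursively
isomorphic to its full second-order theory.
\end{col*}

In particular the reducibility of the second-order theory of $\om_2$ to its
monadic theory, obtained in \cite{GMS} from a weakly compact cardinal, is
consistent relative to $ZFC$. As the translation does not depend on $\kp$, it
also deals with the class of all ordinals.

\begin{thm*}[\ref{class}] $(V=L)$
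The monadic theory of well-orders is recursively isomorphic to the set of valid
second-order sentences. The L\"owenheim and Hanf numbers of monadic logic over
well-orders both equal the L\"owenheim number of second-order logic.
\end{thm*}

The paper is arranged as follows. In Section 2 we attach to each stationary $E$
a definable algebra $\Delta(E)$. If $E$ consists of points of the greatest
possible cofinality, then $\Delta(E)$ is the algebra of sets which can be
computed by searching through $L$ at each point of $E$. We construct
$\diamondsuit$-sequences which are computable in this sense.

Section 3 contains the central step (Theorem \ref{ideals}): for each $k$ a
single formula defines in $\B_\kp$, from parameters, every normal ideal of
$\Delta(E)$ with a set of generators which is $\Sigma_k$ over $L_{\kp^+}$.
Section 4 uses this twice, first to define a Boolean-valued copy of
$L_{\kp^+}$, and then to recognise the parameters which give a correct copy.

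Section 5 gives the applications. Besides those above, we see that in $L$
subtlety and ineffability are, like weak compactness, first-order properties of
stationary reflection. We also show that the monadic theory of well-orders is
undecidable in all set-generic extensions of $L$.

Several ideas are borrowed. Condensation is used to represent $\Sigma_1$ facts
by clubs in \cite{FFKM} and \cite{HK}. Lemma \ref{diamond} elaborates Jensen's
proof of $\diamondsuit$. Lemma \ref{realise} is a comparison of witnesses in
the manner of Rosser, modelled on the construction of partially conservative
sentences of arithmetic (see \cite{Li}). The plan of defining ideals by
induction on their complexity comes from Harrington and Nies \cite{HN} and Nies
\cite{Ni}. Boolean-valued interpretations in monadic theories go back to
\cite{Sh75} and \cite{GS}.

\subsection{Preliminaries and Notation}

We follow the notation of \cite{J03}. We assume $V=L$ everywhere except in
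Section 5.3, and use the following facts, for which see \cite{De} and
\cite{Je72}. Here $\theta$ is any uncountable cardinal.

\begin{enumerate}[label=(L\arabic*)]
\item $GCH$ holds and $L_\theta=H_\theta\prec_{\Sigma_1}L$. Each $L_\nu$ is an
initial segment of $<_L$, and $L_\theta$ has order type $\theta$. A relation
which is $\Sigma_1$-definable without parameters can be uniformised by a
partial function of the same kind.
\item The transitive collapse of an elementary submodel of $L_\theta$ is a
level of $L$. There is a sentence $\sigma$, true in each
$\la L_\theta,\in,<_L\ra$, all of whose transitive models are (provably in
$ZFC$) of the form $\la L_\nu,\in,<_L\ra$. We take $\sigma$ to include
Extensionality and the statement that $<$ is a strict linear order containing
$\in$.
\item ($\Box_\mu$) For each infinite cardinal $\mu$ there are clubs
$C_\alp\sbs\alp$, for limit $\alp<\mu^+$, such that $\ot(C_\alp)\leq\mu$, and
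$C_\bt=C_\alp\cap\bt$ whenever $\bt<\alp$ is a limit point of $C_\alp$.
\item (Global $\Box$) There are clubs $C_\alp\sbs\alp$, for singular limit
ordinals $\alp$, such that $\ot(C_\alp)<\alp$, and each limit point $\bt<\alp$
of $C_\alp$ is singular with $C_\bt=C_\alp\cap\bt$.
\end{enumerate}

Throughout, $\kp$ is regular and uncountable and $\lmb=\kp^+$. ``Almost all''
means all but non-stationarily many, and ``for large $s$'' means for all
sufficiently large $s<\lmb$. We name elements of $\B_\kp$ by their
representatives. So $X\leq Y$ says that $X\setminus Y$ is non-stationary and
$X=0$ that $X$ is non-stationary, while $X=\emp$ has its literal meaning. We
say that $X$ \emph{meets} $Y$ if $X\cap Y\neq0$.

Any $\kp$ elements of $\B_\kp$ have a supremum, given by their diagonal union,
and intersection distributes over it. An ideal or algebra of such elements is
\emph{normal} if it is closed under these suprema. The normal ideal generated
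by $\F$ in a normal algebra consists of the elements lying below a supremum of
at most $\kp$ members of $\F$. These suprema are preserved on taking the
quotient by a normal ideal.

A family of subsets of $\kp$ is called $\Sigma_k$ if it is $\Sigma_k$-definable
over $L_\lmb$ with parameters. Since $L_\lmb$ satisfies Collection, bounded
quantifiers do not affect this. The relation $X\leq Y$ and the function $d$ are
$\Sigma_1$.

The definition of $\B_\gm$ makes sense for any ordinal $\gm$ of uncountable
cofinality, and a club of order type $\cf(\gm)$ induces an isomorphism
$\B_\gm\cong\B_{\cf(\gm)}$. Being club and having uncountable cofinality are
monadic notions. Hence first-order sentences about $\B_\gm$ translate, uniformly
in $\gm$, into monadic sentences about $\la\gm,<\ra$.

\section{Traces and Decided Sets}

\subsection{Definitions and Basic Properties}

We need the traces of \cite{BW} only for the level $L_\lmb$.

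\begin{defn}
Let $p\sbs L_\lmb$ be finite. For $\alp<\kp$ let $M_\alp$ be the Skolem hull of
$\alp\cup p\cup\{\kp\}$ in $L_\lmb$. The \emph{trace} of $p$ is
$$\tr(p)=\{\alp<\kp:M_\alp\cap\kp=\alp\}.$$
For $\alp\in\tr(p)$ we write $\pi_\alp:M_\alp\cong L_{\nu_\alp}$ for the
transitive collapse.
\end{defn}

\begin{lem}\label{trace}
The trace is club in $\kp$. If $\alp\in\tr(p)$ then:
\begin{enumerate}
\item $\pi_\alp(\kp)=\alp$, and $\pi_\alp(X)=X\cap L_\alp$ for each
$X\sbs L_\kp$ in $M_\alp$;
\item $\alp$ lies in no non-stationary subset of $\kp$ which belongs to
$M_\alp$.
\end{enumerate}
\end{lem}

\pf The $M_\alp$ form a continuous chain of sets of size less than $\kp$, so
the trace is club. (1) holds because $M_\alp\cap L_\kp=L_\alp$. For (2), a
non-stationary set in $M_\alp$ is disjoint from some club $C\in M_\alp$. By
elementarity $C$ is unbounded in $\alp$, so $\alp\in C$. \QED

\begin{defn}
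A \emph{procedure} is a partial function $\Phi$ on $L$ with a fixed
parameter-free $\Sigma_1$ definition $\psi(x,y)$ of its graph. We say $\Phi(a)$
\emph{halts by stage} $\nu$ if $a\in L_\nu$ and
$L_\nu\vDash\exists y\,\psi(a,y)$.

A function $f$ is \emph{computable on} $E\sbs\kp$ if there are a procedure
$\Phi$ and $P\sbs\kp$ such that $f(\alp)=\Phi(\alp,P\cap\alp)$ for almost all
$\alp\in E$.
\end{defn}

By G\"odel pairing, a single $P$ can code $\kp$ many subsets of $\kp$, in such
a way that for almost all $\alp$ the set $P\cap\alp$ codes the restrictions to
$\alp$ of the first $\alp$ of them. Procedures can be composed, and by
Collection they can be applied to all terms of a sequence at once. Whether
$\Phi(a)$ halts by stage $\nu$ is determined from $a$ and $\nu$ by a total
procedure.

\begin{lem}\label{cond}
Let $N\prec L_\lmb$ have collapsing map $\pi$. If $a\in N$ and $\Phi(a)=b$ then
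$b\in N$ and $\Phi(\pi(a))=\pi(b)$.
\end{lem}

\pf By (L1), $L_\lmb\vDash\exists y\,\psi(a,y)$, and the only possible $y$ is
$b$. So $b\in N$ and the collapse of $N$ satisfies $\psi(\pi(a),\pi(b))$. This
statement is upward absolute. \QED

\begin{defn}
Let $E\sbs\kp$ consist of ordinals of uncountable cofinality. A set $A\sbs\kp$
is \emph{decided on} $E$ if $E\cap d(A)\cap d(\kp\setminus A)=0$. We set
$$\Delta(E)=\{E\cap d(A):A\text{ is decided on }E\}\sbs\B_\kp$$
and
$$S_\kp=\{\alp<\kp:\cf(\alp)=|\alp|>\om\}.$$
\end{defn}

Thus $A$ is decided on $E$ when, for almost all $\alp\in E$, it contains or is
disjoint from a club subset of $\alp$. The family $\Delta(E)$ is $\Sigma_1$,
and it is first-order definable from $E$ in $\B_\kp$. Note that $S_\kp$ is
stationary exactly when $\kp$ is suitable.

By (L1) we may fix a procedure $\Theta$ with the following property for
$\cf(\alp)>\om$ and $a\sbs\alp$. The value $\Theta(\alp,a)$ is $1$ if $a$
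contains a club of $\alp$, is $0$ if $a$ is disjoint from one, and is otherwise
undefined.

\begin{lem}\label{comp}
Let $X\sbs E\sbs S_\kp$. Then $X\in\Delta(E)$ iff the characteristic function
of $X$ is computable on $E$.
\end{lem}

\pf If $A$ is decided on $E$ then $\Theta(\alp,A\cap\alp)$ computes membership
in $E\cap d(A)$. For the converse we may assume that $\kp$ is suitable.

We first choose sets $y_\bt\sbs\bt$, for limit $\bt<\kp$, so that almost every
$\alp\in S_\kp$ has a club subset $c$ of order type $|\alp|$ for which
$\la y_\bt:\bt\in c\ra$ is a continuous increasing chain of sets of size less
than $|\alp|$, with union $\alp$. If $\kp$ is Mahlo then almost all members of
$S_\kp$ are regular, and $y_\bt=\bt$ will do. If $\kp=\mu^+$, take the sequence
of (L3) and surjections $h_\gm:\mu\to\gm$ for $0<\gm<\kp$, and set
$$y_\bt=\{h_\gm(i):0<\gm\in C_\bt,\ i<\ot(C_\bt)\}.$$
When $\cf(\alp)=\mu$, coherence shows that the set of limit points of $C_\alp$
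below $\alp$ serves as $c$.

Suppose $\Phi$ and $P$ compute the characteristic function of $X$. Let
$P_\bt\sbs\ot(y_\bt)$ be the image of $P\cap y_\bt$ under the collapse of
$y_\bt$, and put
$$A=\{\bt<\kp:\bt\text{ is a limit and }\Phi(\ot(y_\bt),P_\bt)=1\}.$$
Take $\alp\in E$ with a club $c$ as above and with $\Phi(\alp,P\cap\alp)=i$.
Choose a continuous chain $\la N_\bt:\bt\in c\ra$ of elementary submodels of
$L_\lmb$, of size less than $|\alp|$, which contain $\alp$ and $P\cap\alp$ as
elements and whose union includes $\alp$. As $|\alp|$ is regular and
uncountable, $N_\bt\cap\alp=y_\bt$ for club many $\bt<\alp$. For these $\bt$ the
collapse of $N_\bt$ sends $(\alp,P\cap\alp)$ to $(\ot(y_\bt),P_\bt)$, so
$\Phi(\ot(y_\bt),P_\bt)=i$ by Lemma \ref{cond}. Hence $A$ contains a club of
$\alp$ if $i=1$, and is disjoint from one if $i=0$. \QED

\begin{col}\label{normal}
If $E\sbs S_\kp$ then $\Delta(E)$ is a normal Boolean algebra with greatest
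element $E$. If $E'\sbs E$ and $X\in\Delta(E)$ then $X\cap E'\in\Delta(E')$.
\end{col}

\pf Only normality needs comment. Let $A_\xi$ be decided on $E$ for each
$\xi<\kp$. For almost all $\alp\in E$ every term of
$\la\Theta(\alp,A_\xi\cap\alp):\xi<\alp\ra$ is defined. This sequence is
therefore computable on $E$, and it tells us whether $\alp$ is in the diagonal
union of the sets $d(A_\xi)$. \QED

\subsection{Computable $\diamondsuit$-sequences}

Let $\la x_s:s<\lmb\ra$ enumerate $\mathcal P(\kp)$ in the order $<_L$.

\begin{defn}
Let $E\sbs S_\kp$ be stationary. A \emph{diamond over} $E$ is a pair $(E',u)$
such that:
\begin{enumerate}
\item $E'\sbs E$, and $u$ is a function with domain $E'$, computable on $E'$,
with $u(\alp)\sbs\alp$ for all $\alp\in E'$;
\item for each $s<\lmb$ the set
$$u_s=\{\alp\in E':u(\alp)=x_s\cap\alp\}$$
meets every non-zero member of $\Delta(E)$.
\end{enumerate}
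\end{defn}

By Lemma \ref{comp} the $u_s$ belong to $\Delta(E')$. Distinct ones have
bounded intersection, and the map $s\mapsto u_s$ is $\Sigma_1$. So on shrinking
$E$ to $E'$ we gain an antichain of size $\lmb$ which is independent of the old
algebra.

\begin{lem}\label{diamond}
There is a diamond over each stationary $E\sbs S_\kp$.
\end{lem}

\pf We define a partial function $u$ on $E$ by recursion, and let $E'$ be its
domain. Suppose $\alp\leq\kp$ and $u\restriction\alp$ is known. An
\emph{$\alp$-candidate} is a triple $(x,A,C)$ of subsets of $\alp$, with $C$
club in $\alp$, such that for every $\bt\in C\cap E$ there is a club subset $c$
of $\bt$ in $L_\alp$ satisfying one of:
\begin{enumerate}[label=(\roman*)]
\item $c\cap A=\emp$;
\item $c\sbs A$, and $u(\bt)$ is undefined or different from $x\cap\bt$.
\end{enumerate}
This is a $\Delta_0$ condition in the parameters $L_\alp$, $E\cap\alp$ and
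$u\restriction\alp$.

For $\alp\in E$ we look for an $\alp$-candidate $(x,A,C)$ such that $A$
contains a club of $\alp$, while for every $<_L$-earlier $\alp$-candidate
$(x',A',C')$ the set $A'$ is disjoint from a club of $\alp$. There is at most
one. If there is one we set $u(\alp)=x$, and otherwise $u(\alp)$ is undefined.
The condition on $x$ is $\Sigma_1$ in $\alp$, $E\cap\alp$ and
$u\restriction\alp$. So $u$ is computable on $E'$, using a set $P$ which codes
$E$ and $u$.

Suppose $(E',u)$ is not a diamond. Then there is a $\kp$-candidate $(x,A,C)$
with $E\cap d(A)$ stationary, and we take the $<_L$-least such. Choose
$$\alp\in E\cap d(A)\cap\tr(\{E,u,x,A,C\}).$$
Then $\alp\in C$, and (i) is impossible at $\bt=\alp$. So $A$ contains a club
of $\alp$, and we do not have $u(\alp)=x\cap\alp$.

Now $(x\cap\alp,A\cap\alp,C\cap\alp)=\pi_\alp(x,A,C)$ is an $\alp$-candidate.
Any earlier $\alp$-candidate lies in $L_{\nu_\alp}$, and so is the image of a
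$\kp$-candidate $(x',A',C')\in M_\alp$ which precedes $(x,A,C)$. By minimality
$E\cap d(A')$ is non-stationary. By Lemma \ref{trace}(2) we have
$\alp\notin d(A')$, so $A'\cap\alp$ is disjoint from a club of $\alp$. The
definition now gives $u(\alp)=x\cap\alp$, a contradiction. \QED

The computation of a diamond must outlast every computation which halts
throughout $E$:

\begin{lem}\label{time}
Let $(E',u)$ be a diamond over $E$. There is an ordinal-valued function $t$,
computable on $E'$, with the following property. If $\Phi$ is a procedure,
$x,P\sbs\kp$, and $\Phi(\alp,x\cap\alp,P\cap\alp)$ is defined for almost all
$\alp\in E$, then it halts by stage $t(\alp)$ for almost all $\alp\in E'$.
\end{lem}

\pf Let $\Psi$ and $Q$ compute $u$, and let $t(\alp)$ be the least stage by
which $\Psi(\alp,Q\cap\alp)$ halts. Given $\Phi,x,P$, let $f(\alp)$ be the
least stage by which $\Phi(\alp,x\cap\alp,P\cap\alp)$ halts. Then $f$ is
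computable on $E$. Consider the $\alp\in E$ for which $\Psi(\alp,Q\cap\alp)$
halts by stage $f(\alp)$. Put $\alp$ in $Z_0$ if the value is empty, and in
$Z_1$ otherwise. Both sets are in $\Delta(E)$ by Lemma \ref{comp}. But $Z_0$
does not meet $u_s$ when $x_s=\kp$, and $Z_1$ does not meet $u_s$ when
$x_s=\emp$. So $Z_0=Z_1=0$, and $f(\alp)<t(\alp)$ for almost all $\alp\in E'$.
\QED

\subsection{Points of Greatest Cofinality}

For the translation to be uniform in $\kp$ we must recognise the subsets of
$S_\kp$ inside $\B_\kp$.

\begin{prop}\label{top}
Let $E\sbs d(\kp)$. Then $E\leq S_\kp$ iff for every non-zero $E'\leq E$ there
is $A\sbs\kp$ such that each non-zero member of $\Delta(E')$ meets both $d(A)$
and $\kp\setminus d(A)$. Hence ``$E\leq S_\kp$'' is expressed in $\B_\kp$ by a
first-order formula independent of $\kp$.
\end{prop}

\pf Suppose $E'\sbs S_\kp$ is stationary, and take a diamond $(E'',u)$ over
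$E'$. By Lemma \ref{comp} there is $A$ such that $E''\cap d(A)$ equals
$\{\alp\in E'':u(\alp)=\emp\}$ in $\B_\kp$. Each non-zero member of
$\Delta(E')$ meets this set, and also meets $\{\alp\in E'':u(\alp)=\alp\}$. So
$A$ is as required.

Now suppose $E\setminus S_\kp$ is stationary. Its members are singular, so we
can use the sequence of (L4). By Fodor's Lemma there are $\eta$ and a stationary
$E'\sbs E\setminus S_\kp$ with $\ot(C_\alp)=\eta$ for all $\alp\in E'$. Fix a
club $c\sbs\eta$ of order type $\cf(\eta)$. For $\alp\in E'$ we have
$|c|<|\alp|$, and so $2^{|c|}<\kp$.

Let $A\sbs\kp$ be given, and write $C_\alp(i)$ for the $i$-th element of
$C_\alp$. For some $q\sbs c$ the set
$$Z=\{\alp\in E':\forall i\in c\ (C_\alp(i)\in A\leftrightarrow i\in q)\}$$
is stationary. Let $B$ be the set of singular limit $\bt<\kp$ such that
$$\forall i\in c\cap\ot(C_\bt)\ (C_\bt(i)\in A\leftrightarrow i\in q).$$
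If $\alp\in Z$ then all limit points of $C_\alp$ are in $B$. If
$\alp\in E'\setminus Z$ then all sufficiently large ones are outside $B$. Thus
$Z\in\Delta(E')$. But for $\alp\in Z$ we have $\alp\in d(A)$ iff $q$ is
stationary in $\eta$. So $Z$ is contained in or disjoint from $d(A)$. \QED

\section{Defining Ideals}

In this section $E\sbs S_\kp$. A \emph{$\Sigma_k$-ideal} of $\Delta(E)$ is a
normal ideal, possibly improper, generated by a $\Sigma_k$ family.

\subsection{The $\Sigma_1$ Case}

\begin{lem}\label{realise}
If $J$ is a $\Sigma_1$-ideal of $\Delta(E)$ then there is $W\sbs E$ such that
$$J=\{Z\in\Delta(E):Z\cap W=0\}.$$
\end{lem}

\pf Let $\mathcal A$ be the family of $A\sbs\kp$ such that $E\cap d(A)$ is
equal in $\B_\kp$ to one of the given generators. This family is $\Sigma_1$.
Each element of $L_\lmb$ is coded by a subset of $\kp$, so there are $P\sbs\kp$
and a $\Delta_0$ formula $\rho$ such that for $A\sbs\kp$
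$$A\in\mathcal A\quad\text{iff}\quad\exists w\in L_\lmb\ \rho(w,A,\kp,P).$$
We define $W$ by recursion. Given $W\cap\alp$, put $\alp\in W$ iff $\alp\in E$
and for some ordinal $\nu$:
\begin{enumerate}[label=(\alph*)]
\item there are subsets $A,C$ of $\alp$ in $L_\nu$, with $A$ stationary and $C$
club in $\alp$, such that $C\cap W\cap d(A)=\emp$;
\item there are no $w,A\in L_\nu$ such that $A$ is a stationary subset of
$\alp$ and $\rho(w,A,\alp,P\cap\alp)$.
\end{enumerate}
Here stationarity and $d$ have their real meaning, and are not relativised to
$L_\nu$.

\medskip
{\em Claim 1:} If $A\in\mathcal A$ then $W\cap d(A)=0$.

Otherwise take $\alp\in W\cap d(A)\cap\tr(\{A,P,W\})$, and let $\nu$ witness
that $\alp\in W$. There is $w\in M_\alp$ with $\rho(w,A,\kp,P)$. So
$\rho(\pi_\alp(w),A\cap\alp,\alp,P\cap\alp)$ holds, and (b) gives
$\nu<\nu_\alp$. The sets in (a) are therefore of the form $A'\cap\alp$ and
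$C'\cap\alp$, where $A',C'\in M_\alp$ are subsets of $\kp$ and $C'$ is club.
The set $C'\cap W\cap d(A')$ belongs to $M_\alp$ and has no element below
$\alp$. By elementarity it is empty. But $\alp$ is an element of it.

\medskip
{\em Claim 2:} If $W\cap d(A)=0$ then $E\cap d(A)$ lies below a supremum of at
most $\kp$ generators.

Take a club $C$ with $C\cap W\cap d(A)=\emp$, and let
$\alp\in E\cap d(A)\cap\tr(\{A,C,P\})$. Then $\alp\in C$, so $\alp\notin W$.
The sets $A\cap\alp$ and $C\cap\alp$ show that $\nu_\alp$ satisfies (a). It must
therefore fail (b). Applying $\pi_\alp^{-1}$ to a counterexample, we find
$A'\in\mathcal A\cap M_\alp$ with $\alp\in d(A')$.

Enumerate $\mathcal A\cap\bigcup_{\alp<\kp}M_\alp$ as $\la A_\xi\ra$, in length
at most $\kp$. For almost all $\alp$ each member of $\mathcal A\cap M_\alp$ has
index less than $\alp$. So almost all of $E\cap d(A)$ is in the diagonal union
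of the sets $E\cap d(A_\xi)$.

\medskip
As $\{Z\in\Delta(E):Z\cap W=0\}$ is a normal ideal, the two claims give the
lemma. \QED

\subsection{The General Case}

To remove a quantifier from the definition of an ideal we write the ideal as a
limit of $\lmb$ approximations, and store these on the pieces of a diamond.

\begin{thm}\label{ideals}
For each $k\geq1$ there is a first-order formula $\iota_k(Y,E,\vec w)$ in the
language of $\B_\kp$, independent of $\kp$, such that for every $E\sbs S_\kp$:
\begin{enumerate}
\item for all parameters $\vec w$, the set
$\{Y:\B_\kp\vDash\iota_k(Y,E,\vec w)\}$ is a normal ideal of $\Delta(E)$;
\item every $\Sigma_k$-ideal of $\Delta(E)$ is of this form.
\end{enumerate}
\end{thm}

\pf Let $\iota_1(Y,E,W)$ say that $Y\in\Delta(E)$ and $Y\cap W=0$. Then (1) is
clear and (2) is Lemma \ref{realise}.

Suppose we have $\iota_k$. The parameters of $\iota_{k+1}$ are $E'$, $W$ and
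$\vec w$. Let $I$ and $J'$ be the normal ideals of $\Delta(E\cap E')$ defined by
$\iota_1$ from $W$ and by $\iota_k$ from $\vec w$, respectively. The formula
$\iota_{k+1}$ says that $Y\in\Delta(E)$ and
\begin{equation}
\exists z\in I\ \forall z'\in I\quad (Y\cap z')\setminus z\in J'.\tag{$*$}
\end{equation}
The sets satisfying $(*)$ are closed downwards. If $z_\xi$ is a witness for
$Y_\xi$ for each $\xi<\kp$, then $\bigvee z_\xi$ is a witness for
$\bigvee Y_\xi$. This gives (1).

For (2) we may assume that $E$ is stationary. Let $J$ be generated by
$$\F=\{Y:L_\lmb\vDash\exists a\,\forall b\,\rho(a,b,Y)\}\sbs\Delta(E),$$
where $\rho$ is $\Sigma_{k-1}$ with parameters. For $s<\lmb$ set
$$\F_s=\{Y\in L_s\cap\Delta(E):\exists a\in L_s\,\forall b\in L_s\
L_\lmb\vDash\rho(a,b,Y)\},\qquad j_s=\bigvee\F_s.$$
Then $j_s\in\Delta(E)$, and the relation $Y\in\F_s$ is $\Sigma_k$. Each member
of $\F$ is in $\F_s$ for large $s$. On the other hand, for unboundedly many $s$
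the level $L_s$ is an elementary submodel of $L_\lmb$ containing the parameters,
and then $\F_s\sbs\F$ and $j_s\in J$. As $\lmb$ is regular we have, for
$Y\in\Delta(E)$,
$$Y\in J\quad\text{iff}\quad Y\leq j_s\text{ for large }s.$$

Take a diamond $(E',u)$ over $E$. In $\Delta(E')$ let $I$ be the normal ideal
generated by the $u_s$, and $J'$ that generated by
$\{Y\cap u_s:s<\lmb,\ Y\in\F_s\}$. These are a $\Sigma_1$-ideal and a
$\Sigma_k$-ideal, so there are parameters $W$ and $\vec w$ defining them.

Each member of $I$ lies below $\bigvee_{s<s_0}u_s$ for some $s_0<\lmb$. Hence
$(*)$ holds iff $Y\cap u_s\in J'$ for large $s$. As the $u_s$ are pairwise
disjoint in $\B_\kp$, we have $Y\cap u_s\in J'$ iff $Y\cap u_s\leq j_s$.
Finally $u_s$ meets every non-zero member of $\Delta(E)$, so this last condition
is equivalent to $Y\setminus j_s=0$. Thus $(*)$ defines $J$. \QED

\section{Interpreting $L_{\kp^+}$}

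\subsection{Systems and Frames}

We first describe the parameters of the interpretation and the conditions to be
placed on them. The intended example is given in section 4.2. In it we have
disjoint sets $r_\xi$ for $\xi<\lmb$, and an algebra $\K$ of truth values
independent of them. A ``point'' is then a set $\bigvee_\xi(b_\xi\cap r_\xi)$,
which stands for the ordinal $\xi$ with truth value $b_\xi\in\K$.

Below, $G$ ranges over the three symbols $\neq$, $<$ and $\in$.

\begin{defn}\label{system}
A \emph{system} consists of sets $E\leq E_0\leq S_\kp$, together with normal
ideals $I$, $R$, $T^G_0$ and $T^G_1$ of $\Delta(E)$. Given a system we set
\begin{align*}
\A&=\{Z\cap E:Z\in\Delta(E_0)\},\\
J&=\{X\in\Delta(E):\exists z\in I\ \forall z'\in I\ \ X\cap z'\leq z\},\\
\A^*&=\{b\in\Delta(E):\exists z\in I\ \forall z'\in I\ \exists Z\in\A\ \
(b\mathbin{\triangle}Z)\cap z'\leq z\},
\end{align*}
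where $\triangle$ is symmetric difference. We say $Z$ \emph{separates} $X$ from
$Y$ if $X\leq Z$ and $Y\cap Z=0$, and we write $X\perp Y$ if some $Z\in\A$ does
so. For $X,Y\in R$ we write $X\perp_G Y$ if
$$\exists z\in I\ \forall a_0\in T^G_0\ \forall a_1\in T^G_1\quad
(X\cap a_0)\setminus z\ \perp\ (Y\cap a_1)\setminus z.$$
\end{defn}

By Corollary \ref{normal}, $\A$ is a normal subalgebra of $\Delta(E)$. Taking
suprema of witnesses, we see that $J$ is a normal ideal and that $\A^*$ is a
normal subalgebra including $J$. We set
$$\D=\Delta(E)/J\qquad\text{and}\qquad\K=\A^*/J.$$
So $\K$ is a subalgebra of $\D$, closed under suprema of $\kp$ elements. The
first condition on a system is:

\begin{enumerate}[label=(F\arabic*)]
\item $J$ is proper, $J\sbs R$, and the relations $\perp_G$ depend only on the
classes of their arguments modulo $J$.
\end{enumerate}

Given this, we calculate in $\D$. A \emph{point} is a maximal element of
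$\{X\in R/J:X\perp_{\neq}X\}$. If $X,Y$ are points and $G$ is $<$ or $\in$,
then $\val{X\,G\,Y}$ denotes the unique $c\in\K$, if there is one, such that
$$\forall b\in\K\quad\big(b\cap c=0\ \leftrightarrow\
(X\cap b)\perp_G Y\big).$$
We let $\val{X=Y}$ be the complement of $\val{X<Y}\cup\val{Y<X}$.

\begin{enumerate}[label=(F\arabic*),start=2]
\item There is a point, all these values exist, and they satisfy the axioms of
equality.
\end{enumerate}

The points now form a Boolean-valued structure, in which formulae take values
in the completion of $\K$. For $b\in\K$, the relation $b\leq\val\phi$ is
first-order definable from the system, effectively in $\phi$. Indeed
$b\leq\val{\neg\phi}$ iff no non-zero $b'\leq b$ in $\K$ has $b'\leq\val\phi$,
while conjunction and universal quantification commute with ``$b\leq$''.

Call $U\in R/J$ a \emph{cut} if for each point $Y$ there is $b_Y\in\K$ with
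$U\cap Y=b_Y\cap Y$, and any such elements satisfy
$\val{Y'<Y}\cap b_Y\leq b_{Y'}$. A point $X$ \emph{tops} $U\in\D$ if
$U\cap Y=\val{Y<X}\cap Y$ for every point $Y$.

\begin{enumerate}[label=(F\arabic*),start=3]
\item If $X,Y$ are points then $X\cap Y=X\cap\val{X=Y}$, and $X\cap b\neq0$ for
all non-zero $b\in\K$.
\item The sentence $\sigma$ of (L2) has value $1$.
\item Every cut is topped by a point.
\end{enumerate}

\begin{defn}
A \emph{frame} is a system satisfying (F1)--(F5). A normal ideal $N\supseteq J$
of $\Delta(E)$ is \emph{inductive} if every point which tops a member of $N/J$
is in $N/J$.
\end{defn}

\subsection{The Standard Frame}

Assume in this subsection that $\kp$ is suitable. Take a diamond $(E_0,e)$ over
$S_\kp$, and a diamond $(E,r)$ over $E_0$. From now on we write $e_s$ for
$e_s\cap E$. The $e_s$ $(s<\lmb)$ are then pairwise disjoint non-zero members of
$\A$. The $r_\xi$ $(\xi<\lmb)$ are pairwise disjoint members of $\Delta(E)$, and
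each of them meets every non-zero member of $\A$.

Let $I$ be the normal ideal of $\Delta(E)$ generated by the $e_s$. As in the
proof of Theorem \ref{ideals}, and using the normality of $\A$, we have for
$X,b\in\Delta(E)$:
\begin{align*}
X\in J&\quad\text{iff}\quad X\cap e_s=0\text{ for large }s,\\
b\in\A^*&\quad\text{iff}\quad b\cap e_s\in\A\text{ for large }s.
\end{align*}
Thus $J$ is proper. If $b\in\A^*\setminus J$ then $b\cap e_s$ is a non-zero
member of $\A$ for unboundedly many $s$. Consequently, in $\D$,
\begin{equation}
b\cap r_\xi\neq0\quad\text{for all non-zero }b\in\K\text{ and all }\xi<\lmb.
\tag{$\dagger$}
\end{equation}
Let $R$ be the normal ideal generated by $J$ and the $r_\xi$.

\begin{lem}\label{glue}
Let $X,Y\in\Delta(E)$. Then $X\cap e_s\perp Y\cap e_s$ for large $s$ iff some
member of $\K$ separates $X$ from $Y$ in $\D$.
\end{lem}

\pf If $b\in\A^*$ separates them modulo $J$ then $b\cap e_s$ will do for large
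$s$.

For the converse let $P\sbs\kp$ code $E_0,E,e,X$ and $Y$. The statement that
$A$ is decided on $E_0$ and $E\cap d(A)$ separates $X\cap e_s$ from
$Y\cap e_s$ is $\Sigma_1$ in $\kp,x_s,P$ and $A$, uniformly in $s$. By (L1)
there is a procedure $\Gamma$ such that $A_s=\Gamma(\kp,x_s,P)$ is such a set
$A$ whenever one exists, and hence for large $s$. Put
$$\Phi(\alp,x,p)=\Theta(\alp,\Gamma(\alp,x,p)).$$
Suppose $A_s$ is defined. By Lemma \ref{cond} we have
$\Gamma(\alp,x_s\cap\alp,P\cap\alp)=A_s\cap\alp$ for all
$\alp\in\tr(\{x_s,P\})$. So for almost all $\alp\in E_0$ the value
$\Phi(\alp,x_s\cap\alp,P\cap\alp)$ is defined, and is $1$ just when
$\alp\in d(A_s)$.

Let $t$ be given by Lemma \ref{time} for the diamond $(E,r)$, and set
$$b=\{\alp\in E:\Phi(\alp,e(\alp),P\cap\alp)\text{ halts by stage }t(\alp)
\text{ with value }1\}.$$
As $e$ and $t$ are computable on $E$, Lemma \ref{comp} gives $b\in\Delta(E)$.
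For $\alp\in e_s$ we have $e(\alp)=x_s\cap\alp$. So by the choice of $t$, we
have $b\cap e_s=d(A_s)\cap e_s$ in $\B_\kp$ whenever $A_s$ is defined. Hence
$b\in\A^*$, and $b$ separates $X$ from $Y$ modulo $J$. \QED

It remains to choose the ideals $T^G_i$. We shall use each $e_s$ to test just
one pair $r_\xi,r_\eta$, distributing the pairs so that no failure of
separation escapes being tested. For $X,Y\in\Delta(E)$ and $\xi,\eta<\lmb$ let
$$B(X,Y,\xi,\eta)=\{s<\lmb:X\cap r_\xi\cap e_s\not\perp
Y\cap r_\eta\cap e_s\}.$$
Define a partial function $\chi=(\chi_0,\chi_1)$ from $\lmb$ to
$\lmb\times\lmb$ as follows. Run through the tuples $(X,Y,\xi,\eta,\zeta)$, with
$\zeta<\lmb$, in the order $<_L$. This takes $\lmb$ steps. Whenever
$B(X,Y,\xi,\eta)$ is unbounded, take its least element $s$ above $\zeta$ and
above all ordinals used so far, and set $\chi(s)=(\xi,\eta)$. Thus if
$B(X,Y,\xi,\eta)$ is unbounded, it has unboundedly many elements $s$ with
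$\chi(s)=(\xi,\eta)$.

Regard each symbol $G$ as a relation on $\lmb$, by transferring $\neq$, $<_L$
and $\in$ from $L_\lmb$ along the $<_L$-increasing enumeration. For $i<2$ let
$T^G_i$ be the normal ideal generated by
$$\{e_s\cap r_{\chi_i(s)}:s\in\operatorname{dom}(\chi),\ \chi(s)\in G\}.$$
This completes the \emph{standard system}. Its families of generators are
defined over $L_\lmb$ from $\kp,E_0,E,e,r$ by formulae which do not depend on
$\kp$. So we can fix a number $k_0$, independent of $\kp$, such that all its
ideals are $\Sigma_{k_0}$-ideals.

\begin{lem}\label{test}
Let $X,Y\in R$. Then $X\perp_G Y$ iff for each $(\xi,\eta)\in G$ some member of
$\K$ separates $X\cap r_\xi$ from $Y\cap r_\eta$ in $\D$.
\end{lem}

\pf We first show that $X\perp_G Y$ is equivalent to:
\begin{equation}
\text{for large $s$, if }\chi(s)=(\xi,\eta)\in G\text{ then }
s\notin B(X,Y,\xi,\eta).\tag{$**$}
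\end{equation}
Suppose $z$ witnesses $X\perp_G Y$. For large $s$ we have $z\cap e_s=0$, and
taking $a_i=e_s\cap r_{\chi_i(s)}$ gives $(**)$. Conversely suppose $(**)$ holds
for all $s\geq s_0$, and let $z=\bigvee_{s<s_0}e_s$. Given $a_0$ and $a_1$,
there is $s_1<\lmb$ such that each $a_i$ lies below the supremum of the
generators of $T_i^G$ with index less than $s_1$. For $s_0\leq s<s_1$ with
$\chi(s)\in G$, choose $Z_s\in\A$ below $e_s$ which separates
$X\cap r_{\chi_0(s)}\cap e_s$ from $Y\cap r_{\chi_1(s)}\cap e_s$. Then
$\bigvee Z_s$ separates $(X\cap a_0)\setminus z$ from
$(Y\cap a_1)\setminus z$.

By the construction of $\chi$, $(**)$ implies that $B(X,Y,\xi,\eta)$ is bounded
for every $(\xi,\eta)\in G$. Suppose conversely that all these sets are bounded.
As $X,Y\in R$ there is $\zeta<\lmb$ such that
$(X\cup Y)\cap e_s\leq\bigvee_{\xi<\zeta}r_\xi$ for all $s\geq\zeta$. So
$B(X,Y,\xi,\eta)\sbs\zeta$ unless $\xi,\eta<\zeta$. At most $\kp$ pairs remain,
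so the sets have a common bound and $(**)$ holds. Now apply Lemma \ref{glue}.
\QED

\begin{prop}\label{standard}
The standard system is a frame, and each of its inductive ideals contains all
the points.
\end{prop}

\pf (F1) follows from Lemma \ref{test}, and we now work in $\D$. By a
\emph{partition} we mean a sequence $\la b_\xi:\xi<\lmb\ra$ of pairwise disjoint
members of $\K$ which are $0$ for large $\xi$ and have supremum $1$. Its
\emph{mixture} is $\bigvee_\xi(b_\xi\cap r_\xi)$.

\medskip
{\em Claim 1:} The points are exactly the mixtures.

Every mixture $X$ satisfies $X\perp_{\neq}X$, by Lemma \ref{test}. Suppose
conversely that $X\perp_{\neq}X$ and $X\leq\bigvee_{\xi<\zeta}r_\xi$, where
$0<\zeta<\lmb$. For distinct $\xi,\eta<\zeta$ let $b_{\xi\eta}\in\K$ separate
$X\cap r_\xi$ from $X\cap r_\eta$. The elements
$$b_\xi=\bigwedge\{b_{\xi\eta}\setminus b_{\eta\xi}:\eta<\zeta,\ \eta\neq\xi\}
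\qquad(\xi<\zeta)$$
are pairwise disjoint, and $X\cap r_\xi\leq b_\xi$. Enlarging $b_0$ gives a
partition whose mixture lies above $X$. Finally, if the mixture of
$\la b_\xi\ra$ lies below that of $\la c_\xi\ra$, then
$b_\xi\cap r_\xi\leq c_\xi$ for all $\xi$. By $(\dagger)$ we get
$b_\xi\leq c_\xi$, so the partitions are equal. The claim follows.

\medskip
{\em Claim 2:} If $X^1,\dots,X^n$ are the mixtures of
$\la b^1_\xi\ra,\dots,\la b^n_\xi\ra$ then
$$\val{\phi(X^1,\dots,X^n)}=\bigvee\{b^1_{\xi_1}\cap\dots\cap b^n_{\xi_n}:
\la\lmb,\in,<\ra\vDash\phi(\xi_1,\dots,\xi_n)\},$$
where $\in$ and $<$ are the relations transferred from $L_\lmb$.

By $(\dagger)$, for $b,c\in\K$ some member of $\K$ separates $b\cap r_\xi$ from
$c\cap r_\eta$ iff $b\cap c=0$. So by Lemma \ref{test},
$(X^1\cap b)\perp_G X^2$ iff $b\cap b^1_\xi\cap b^2_\eta=0$ for all
$(\xi,\eta)\in G$. This gives the claim for $<$ and $\in$, and hence for
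equality. The propositional steps are immediate. For an existential formula the
inequality $\leq$ follows from the inductive hypothesis. For the other, choose a
witness for each tuple $\vec\xi$ which contributes a non-zero term. There are at
most $\kp$ of these, so the witnesses can be combined into one mixture.

\medskip
Claim 2 gives (F2) and (F4). With $(\dagger)$ and the disjointness of the
$r_\xi$ it also gives (F3).

For (F5) let $U$ be a cut. Each $r_\xi$ is a point, so
$U\cap r_\xi=b_\xi\cap r_\xi$ for some $b_\xi\in\K$. The $b_\xi$ decrease with
$\xi$, and they are $0$ for large $\xi$ since $U\in R/J$. Put
$a_\xi=(\bigwedge_{\eta<\xi}b_\eta)\setminus b_\xi$. By induction
$\bigvee_{\eta\leq\xi}a_\eta$ is the complement of $b_\xi$. So $\la a_\xi\ra$ is
a partition, and $\bigvee_{\eta>\xi}a_\eta=b_\xi$. Let $X$ be its mixture. If
$Y$ is the mixture of $\la c_\xi\ra$ then
$$U\cap Y=\bigvee_\xi(b_\xi\cap c_\xi\cap r_\xi)=\val{Y<X}\cap Y.$$
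Thus $X$ tops $U$.

Lastly, $r_\xi$ tops $\bigvee_{\eta<\xi}r_\eta$ by Claim 2. So by induction an
inductive ideal contains every $r_\xi$, and hence every mixture. \QED

\subsection{The Main Result}

We must now exclude frames with non-standard points. This is the second use of
Theorem \ref{ideals}: the standard points generate an ideal of bounded
complexity, so induction can be demanded for it.

\begin{lem}\label{sound}
There is a number $k_1$, independent of $\kp$, with the following property.
Suppose that the ideals of a frame are defined by $\iota_{k_0}$, and that each
inductive $\Sigma_{k_1}$-ideal contains all the points. Then a sentence $\phi$
of set theory has value $1$ in the frame iff $L_\lmb\vDash\phi$.
\end{lem}

\pf We work in $\D$. By recursion on $\xi<\lmb$ we choose points $X_\xi$ such
that for every point $Y$
\begin{equation}
\val{Y<X_\xi}=\bigvee_{\eta<\xi}\val{Y=X_\eta}.\tag{$\ddagger$}
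\end{equation}
Given the earlier points, put $U_\xi=\bigvee_{\eta<\xi}X_\eta$. This is in
$R/J$ by normality. By (F3),
$$U_\xi\cap Y=Y\cap\bigvee_{\eta<\xi}\val{Y=X_\eta}$$
for each point $Y$, and the supremum on the right is in $\K$. For $\eta<\xi$ we
have $\val{Y'<Y}\cap\val{Y=X_\eta}\leq\val{Y'<X_\eta}$. So the earlier cases of
$(\ddagger)$ show that $U_\xi$ is a cut; here the elements $b_Y$ are unique by
(F3). By (F5) some point tops $U_\xi$. Let $X_\xi$ be the $<_L$-least subset of
$\kp$ representing such a point. Then $(\ddagger)$ holds, again by (F3).

Let $N$ be the normal ideal generated by $J$ and the $X_\xi$. Each proper
initial segment of the recursion belongs to $L_\lmb$, and its step is given by a
fixed formula in the parameters of the frame. So $N$ is a $\Sigma_{k_1}$-ideal,
for a number $k_1$ which depends neither on $\kp$ nor on the frame.

We check that $N$ is inductive. Suppose $X$ tops $U\in N/J$, and take $\xi$ with
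$U\leq U_\xi$. Then
$$\val{X_\xi<X}\cap X_\xi=U\cap X_\xi\leq U_\xi\cap X_\xi
=\val{X_\xi<X_\xi}\cap X_\xi=0.$$
So $\val{X_\xi<X}=0$ by (F3). By $(\ddagger)$ and the definition of equality,
$\bigvee_{\eta\leq\xi}\val{X=X_\eta}=1$. Hence $X\leq U_{\xi+1}$, and
$X\in N/J$.

By hypothesis, then, every point $Y$ lies below some $U_\xi$. For that $\xi$,
(F3) gives $\bigvee_{\eta<\xi}\val{Y=X_\eta}=1$.

Let $H$ be a generic filter on $\K$. In $V[H]$ form the two-valued structure
$\mathfrak M$ on the points, in which an atomic formula holds when its value is
in $H$, identifying equal points. By genericity, $\mathfrak M\vDash\phi$ iff
$b\leq\val\phi$ for some $b\in H$. By the last paragraph and $(\ddagger)$, the
$X_\xi$ enumerate $\mathfrak M$ in increasing order. So $\mathfrak M$ is
well-ordered by $<$, with order type the ordinal $\lmb$. As
$\mathfrak M\vDash\sigma$, its membership relation is extensional and contained
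in $<$. Hence $\mathfrak M$ is isomorphic to a transitive model of $\sigma$,
that is, to some $\la L_\nu,\in,<_L\ra$. Now $L_\nu$ and $L_\lmb$ are initial
segments of $<_L$ of the same order type, so they are equal. As this holds for
every $H$, the lemma follows. \QED

\begin{thm}\label{main} $(V=L)$
There is a recursive map $\phi\mapsto\phi^*$, from sentences of set theory to
first-order sentences in the language of $\B_\kp$, such that for every regular
uncountable $\kp$
$$\B_\kp\vDash\phi^*\quad\text{iff}\quad\kp\text{ is suitable and }
L_{\kp^+}\vDash\phi.$$
\end{thm}

\pf Let $\phi^*$ say that there are $E\leq E_0\leq S_\kp$, and parameters
defining ideals $I,R,T^G_i$ of $\Delta(E)$ by means of $\iota_{k_0}$, such that:
\begin{enumerate}
\item the resulting system is a frame;
\item each inductive ideal defined by $\iota_{k_1}$, from any parameters,
contains all the points;
\item $\val\phi=1$.
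\end{enumerate}
By Proposition \ref{top} and section 4.1 this is a first-order sentence,
obtained effectively from $\phi$ and independent of $\kp$. By Theorem
\ref{ideals}(1) any choice of parameters does give a system.

Suppose $\B_\kp\vDash\phi^*$. As $J$ is proper we have $E\neq0$, so $\kp$ is
suitable. By Theorem \ref{ideals}(2), clause (2) covers all inductive
$\Sigma_{k_1}$-ideals. So $L_{\kp^+}\vDash\phi$ by Lemma \ref{sound}.

Conversely suppose $\kp$ is suitable and $L_{\kp^+}\vDash\phi$. The ideals of
the standard system are defined by $\iota_{k_0}$, by Theorem \ref{ideals}(2).
Proposition \ref{standard} gives (1) and (2), and then Lemma \ref{sound} gives
(3). \QED

\section{Some Applications: Complexity and Large Cardinals}

\subsection{Monadic and Second-Order Logic}

Each reduction below can be made one-one by padding sentences. So reductions in
both directions yield a recursive isomorphism, by Myhill's theorem.

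\begin{col}\label{single} $(V=L)$
If $\kp$ is suitable then the first-order theory of $\B_\kp$, the monadic theory
of $\la\kp,<\ra$ and the full second-order theory of $\la\kp,<\ra$ are
recursively isomorphic. Two suitable cardinals have the same monadic theory iff
they have the same second-order theory.
\end{col}

\pf Each of the three theories reduces to the next. The last reduces to the
theory of $L_{\kp^+}$, where $\kp$ is the largest cardinal and every relation on
$\kp$ is a set. By Theorem \ref{main} this reduces in turn to the first. None of
the reductions depends on $\kp$. \QED

Let $\ell_2$ be the \emph{L\"owenheim number} of second-order logic: the
supremum, over satisfiable second-order sentences, of the least size of a model.
For monadic logic over well-orders, the L\"owenheim number $\ell$ is the
supremum, over sentences true in some ordinal, of the least such ordinal. The
\emph{Hanf number} $h$ is the supremum of the ordinals satisfying some monadic
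sentence which is true in only boundedly many ordinals.

\begin{thm}\label{class} $(V=L)$
The monadic theory of well-orders is recursively isomorphic to the set of valid
second-order sentences, and $\ell=h=\ell_2$.
\end{thm}

\pf Let $\psi$ be a second-order sentence. Let $\phi_\psi$ be the sentence of
set theory which says that $\psi$ has a model, the relation quantifiers being
read as set quantifiers. Then $L_{\kp^+}\vDash\phi_\psi$ iff $\psi$ has a model
of size at most $\kp$. Let $\hat\psi$ be the monadic sentence which says of an
ordinal $\gm$ that $\cf(\gm)>\om$ and $\B_\gm\vDash\phi_\psi^*$. By Theorem
\ref{main},
$$\gm\vDash\hat\psi\quad\text{iff}\quad\cf(\gm)\text{ is suitable and $\psi$ has
a model of size at most }\cf(\gm).$$
There are arbitrarily large suitable cardinals. So $\psi$ is satisfiable iff
$\hat\psi$ holds in some ordinal. This reduces second-order validity to the
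monadic theory of well-orders, and shows that $\ell_2\leq\ell$. The converse
reduction holds because well-ordering is a second-order property.

Suppose $\gm$ is the least ordinal satisfying a monadic sentence $\tau$.
Consider the second-order sentence which says that some subset, of smaller
cardinality than the universe, has a well-ordering satisfying $\tau$. It is
satisfiable, and all its models have size greater than $\gm$. Hence
$\ell\leq\ell_2$.

The equality $h=\ell$ is a standard pumping argument, which does not use $V=L$.
With $\gm$ and $\tau$ as above, $\gm$ is the only ordinal which satisfies $\tau$
while none of its proper initial segments does. So $\ell\leq h$. Now let
$\tau$ have quantifier depth $n$ and hold in some $\gm\geq\ell$. There are
finitely many monadic $n$-types of orders, each defined by a sentence. One of
them is realised by arbitrarily large ordinals, and also by some $\bt\leq\ell$.
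Write $\gm=\bt+\delta$. The $n$-type of a sum depends only on the $n$-types of
the summands \cite{Sh75}. So $\bt'+\delta\vDash\tau$ for arbitrarily large
$\bt'$. Thus $h\leq\ell$. \QED

\subsection{Large Cardinals and Stationary Reflection}

Jensen's theorem shows that in $L$ weak compactness is a first-order property of
$\B_\kp$. Theorem \ref{main} gives the same for every second-order property of
Mahlo cardinals.

\begin{col}\label{large} $(V=L)$
For each of the following properties there is a first-order sentence which, for
regular uncountable $\kp$, holds in $\B_\kp$ iff $\kp$ has the property: being
Mahlo, $\Pi^1_n$-indescribable (for a fixed $n\geq1$), subtle, or ineffable.
\end{col}

\pf Each property implies that $\kp$ is Mahlo, and each is expressed by a single
sentence over $L_{\kp^+}$. \QED

\subsection{Generic Extensions of $L$}

Problem 2.7 of \cite{Sh00} asks whether the monadic theory of well-orders is
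decidable in \emph{some} model of set theory. Our construction puts a
restriction on such a model. We use Trakhtenbrot's theorem \cite{Tr}: no
recursive set contains all first-order sentences which have a finite model while
omitting all those which have no model.

\begin{thm}\label{generic}
The monadic theory of well-orders is undecidable in every set-generic extension
of $L$.
\end{thm}

\pf Write the extension as $L[a]$, where $a$ is a subset of an ordinal $\delta$.
Take a regular uncountable $\mu$ greater than $\delta$ and than the size of the
forcing, and let $\kp=\mu^+$. The $\Box_\mu$-sequence of $L$ is still a
$\Box_\mu$-sequence. Also $H_\kp=L_\kp[a]$ and $H_\lmb=L_\lmb[a]$.

Replace the $L$-hierarchy and its well-ordering by those of $L[a]$, allow $a$ as
a parameter in procedures, and put $a$ and all ordinals up to $\delta$ into every
elementary submodel. This is possible in Lemma \ref{comp} because $\delta<\mu$.
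The collapsing maps then fix $a$, and their ranges are levels of $L[a]$. With
these changes the arguments of sections 2.1, 2.2, 3 and 4.2 apply at this $\kp$.
So our formulae define in $\B_\kp$, from parameters, a Boolean-valued structure
in which every sentence true in $L_\lmb[a]$ has value $1$ (Claim 2 of
Proposition \ref{standard}).

For a first-order sentence $\psi$, let $\phi_\psi$ say that $\psi$ holds when
relativised to some non-empty set with appropriate relations. Let
$\psi^\dagger$ be the sentence in the language of $\B_\kp$ which says: for some
parameters, the formulae of section 4.1 define a non-trivial Boolean algebra
$\K$ and a structure satisfying (F2), in which $\val{\phi_\psi}=1$. No mention
of $S_\kp$ is made here.

If $\psi$ has a finite model then $\B_\kp\vDash\psi^\dagger$ for our $\kp$. If
$\psi$ has no model then $\phi_\psi$ is refutable in pure logic. It then has
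value $0$ in every Boolean-valued structure, so $\psi^\dagger$ fails in every
$\B_\gm$. By Trakhtenbrot's theorem, the set of $\psi$ such that $\psi^\dagger$
holds in some $\B_\gm$ is not recursive. \QED

\begin{rem}
We do not settle whether class forcing can make the monadic theory of
well-orders decidable. Nor do we know whether Corollary \ref{single} holds when
$\kp$ is the successor of a singular cardinal, or is inaccessible but not Mahlo.
In those cases $S_\kp$ is non-stationary, and Lemma \ref{comp} gives no
information.
\end{rem}

\end{document}
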